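\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ul}[1]{\underline{#1}}

\title{Compact affine Clifford--Klein forms in dimension seven and isotropic decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no crystallographic group of affine transformations of $\R^7$ has linear part Zariski dense in $SO(4,3)$ or in the split group $G_{2(2)}$. This answers two questions of Abels, Margulis and Soifer. As a consequence, Auslander's conjecture holds for all flat pseudo-Riemannian manifolds of dimension seven, and no closed complete affine $7$-manifold has strongly irreducible linear holonomy.
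\end{abstract}

\section{Introduction}

\subsection{The problem}

Let $V$ be a real vector space of dimension $n$. We write an affine transformation of $V$ as $\gamma x=\ell(\gamma)x+b(\gamma)$. For $L\subset GL(V)$ we have $V=(L\ltimes V)/L$, and the compact Clifford--Klein forms of this homogeneous space come from the following groups.

\begin{definition}
{\rm A group $\Gamma$ of affine transformations of $V$ is \emph{crystallographic} if it acts on $V$ properly discontinuously and cocompactly.}
\end{definition}

Auslander's conjecture \cite{aus} predicts that every crystallographic group is virtually solvable. It was proved for $n\le3$ in \cite{fg}, for $n\le 5$ in \cite{to16}, and for $n\le 6$ in the preprint \cite{ams20}. Now let $n=7$, and suppose that the identity component $L$ of the Zariski closure of $\ell(\Gamma)$ is irreducible. Then $L$ appears in Table \ref{tab}, where $K$ is a maximal compact subgroup of $L$ (see Section \ref{sec:irr}).

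\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|}
\hline
$L$ & $\dim L/K$ & excluded by\\
\hline
compact, $SO_0(2,1)$, $SO_0(6,1)$ & $0$, $2$, $6$ & cohomological dimension\\
\hline
$SO_0(5,2)$ & $10$ & \cite{ams05}\\
\hline
$G_{2(2)}$ & $8$ & \\
\hline
$SO_0(4,3)$ & $12$ & \\
\hline
\end{tabular}
\caption{Irreducible candidates in dimension seven}\label{tab}
\end{table}

The last two rows are the two problems with which Abels, Margulis and Soifer conclude \cite{ams20}. To our knowledge both have remained open.

\begin{question}\label{q}
Is there a crystallographic group of $\R^7$ whose linear part is Zariski dense in $SO(4,3)$? Is there one whose linear part is Zariski dense in $G_{2(2)}$?
\end{question}

The two usual methods fail here. Cohomological dimension gives nothing, because $\dim L/K>7$. Properness alone cannot suffice either, since there are free groups acting properly on $\R^7$ with linear part Zariski dense in $SO(4,3)$ \cite{ams02}. For compact quotients of reductive homogeneous spaces, powerful obstructions have recently been found in \cite{kt,kmt}, but they require the ambient group to be reductive, which $L\ltimes V$ is not.

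\subsection{Results}

Let $L$ be $SO_0(4,3)$ or its subgroup $G_{2(2)}$, realized so that $L$ is stable under transposition. Denote by $\mathcal P$ the set of positive definite symmetric elements of $L$. Suppose that $\Gamma$ is torsion-free and crystallographic, with $\ell(\Gamma)$ Zariski dense in $L$. Choose a continuous function $\psi\ge0$ on $V$ with compact support $C$ such that $\sum_{\gamma\in\Gamma}\psi(\gamma^{-1}y)=1$ for all $y$.

\begin{proposition}\label{prop:split}
There is a continuous map $P:V\to\mathcal P$ such that the elements $\ell(\gamma)^{-1}P(y)$, with $\gamma\in\Gamma$ and $y\in\gamma C$, lie in a compact subset of $L$. Define $w(y)$ by
$$y=w(y)+P(y)w(y).$$
Then $|w(y)|\to\infty$ and $\|P(y)\|\to\infty$ as $y\to\infty$, and $w(y)\cdot y>0$ for $y\ne0$. In particular, $w:V\to V$ is a proper map of degree one.
\end{proposition}

The proof is in Subsection \ref{sub:split}. We show that such a decomposition cannot exist, which answers both parts of Question \ref{q}.

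\begin{theorem}\label{thm:main}
No crystallographic group of $\R^7$ has linear part Zariski dense in $SO(4,3)$ or in $G_{2(2)}$.
\end{theorem}

\begin{theorem}\label{thm:irr}
If $\Gamma$ is a crystallographic group of $\R^7$, then a subgroup of finite index in $\ell(\Gamma)$ preserves a proper non-zero subspace.
\end{theorem}

\begin{theorem}\label{thm:flat}
If $p+q=7$, then every crystallographic subgroup of $O(p,q)\ltimes\R^7$ is virtually solvable.
\end{theorem}

The proof loosely resembles an argument of Boche\'nski and Tralle \cite{bt}, who study standard Clifford--Klein forms. They turn properness and cocompactness into an exact splitting $\mathfrak n=\mathfrak n_h\oplus\mathfrak n_l$. They test this splitting against a vector orthogonal to both factors, which makes the factors into transverse isotropic subspaces, and they move it by a compact group. Their theorems do not apply to our $\Gamma$, but each step has a counterpart. The splitting corresponds to Proposition \ref{prop:split}. The test vector is the one orthogonal to two transverse maximal isotropic subspaces of $V$. The compact group enters through its orbit $S^2$ of negative unit vectors.

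The sign of this orthogonal vector is Margulis's invariant \cite{mar83}. Our Proposition \ref{prop:sign} is a quantitative form of his opposite sign lemma, which was extended to $SO(q+1,q)$ in \cite{ams02}.

\section{Preliminaries}

\subsection{Crystallographic groups}

We use the following known results.

\begin{theorem}[L.~Auslander, see \cite{rag}, Theorem 8.24]\label{thm:aus}
Let $\Gamma$ be a discrete subgroup of a Lie group $G$, and let $R$ be a closed connected solvable normal subgroup. Then the closure of the image of $\Gamma$ in $G/R$ has solvable identity component.
\end{theorem}

\begin{theorem}\label{thm:known}
A crystallographic group $\Gamma$ of $\R^n$ is virtually solvable in each of the following cases:
\begin{enumerate}
\item $n\le5$ \cite{fg,to16};
\item all simple quotients of the identity component of the Zariski closure of $\ell(\Gamma)$ have real rank at most one \cite{to90,so};
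\item $\ell(\Gamma)\subset O(n-2,2)$ \cite{ams05}.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{ams02}]\label{thm:ams}
A properly discontinuous affine group of $\R^{2q+1}$ with linear part Zariski dense in $SO(q+1,q)$ exists if and only if $q$ is odd.
\end{theorem}

After passing to a subgroup of finite index, a crystallographic group $\Gamma$ is torsion-free and has connected Zariski closure. It then acts freely, so every element of the Zariski closure of $\ell(\Gamma)$ has eigenvalue $1$. Its cohomological dimension is $\dim V$. If $W$ is the span of the translations in $\Gamma$, then $\Gamma\cap W$ is a lattice in $W$, and $\Gamma/(\Gamma\cap W)$ acts properly and cocompactly on $V/W$.

\begin{lemma}\label{lem:discrete}
Let $\Gamma$ be crystallographic, and assume that the Zariski closure of $\ell(\Gamma)$ is connected, simple and irreducible. Then $\ell$ is injective on $\Gamma$ and $\ell(\Gamma)$ is discrete.
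\end{lemma}

\begin{proof}
The subspace $W$ is invariant. If $W=V$, then $\ell(\Gamma)$ is finite, so $W=0$. By Theorem \ref{thm:aus} and Zariski density, the Lie algebra of the closure of $\ell(\Gamma)$ is a solvable ideal. Hence it is zero.
\end{proof}

\subsection{Isotropic trivectors}

Until the end of Section \ref{sec:main}, the group $L$ is $SO_0(4,3)$ or $G_{2(2)}$, and $K=L\cap SO(7)$. Write $V=V_+\oplus V_-$ with $\dim V_+=4$ and $\dim V_-=3$. Let $\sigma=\pm1$ on $V_\pm$. The Euclidean product is $x\cdot y$, and the $L$-invariant form is $\langle x,y\rangle=x\cdot\sigma y$. The symbol $\perp$ refers to $\langle\ ,\ \rangle$. Both products extend to $\Lambda^3V$.

In both cases $L$ is split, and the weights of $V$ are zero and the six short roots. Every $P\in\mathcal P$ is conjugate under $K$ to an element of the closed positive chamber. Transporting a weight basis, we obtain orthonormal bases $p_0,\dots,p_3$ of $V_+$ and $m_1,m_2,m_3$ of $V_-$ such that
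$$Pp_0=p_0,\qquad P(p_i\pm m_i)=e^{\pm\lambda_i}(p_i\pm m_i),\qquad\lambda_1\ge\lambda_2\ge\lambda_3\ge0.$$
For $A\in L$ put $N(A)=\|\Lambda^3A\|=\|\Lambda^3A^{-1}\|$. Thus $N(P)=e^{\lambda_1+\lambda_2+\lambda_3}$.

Orient $V_-$. Let $\I$ be the set of decomposable $\xi\in\Lambda^3V$ whose $3$-plane $\ul\xi$ is isotropic and whose component in $\Lambda^3V_-$ is positive. The group $L$ preserves $\I$, and $\I\cup\{0\}$ is closed. Put $D(\xi,\eta)=-\langle\xi,\eta\rangle$. Having oriented $V$, we denote by $[\xi,\eta,x]$ the number $\xi\wedge\eta\wedge x\in\Lambda^7V=\R$.

Let $\xi_P\in\I$ be the unit trivector of the plane spanned by the vectors $p_i+m_i$, and let $\eta_P=-\sigma\xi_P\in\I$. Then
$$P\xi_P=N(P)\xi_P,\qquad P^{-1}\eta_P=N(P)\eta_P,\qquad D(\xi_P,\zeta)=\eta_P\cdot\zeta.$$
Write $\xi_0,\eta_0$ for these trivectors when $P$ lies in the positive chamber. All $\xi_P$ and $\eta_P$ belong to $K\xi_0$. Let $E\subset\Lambda^3V$ be the span of $L\xi_0$.

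\begin{lemma}\label{lem:tri}
\begin{enumerate}
\item For $\xi,\eta\in\I$ we have $\xi\cdot\eta\ge0$ and $D(\xi,\eta)\ge0$. Moreover, $D(\xi,\eta)=0$ if and only if $\ul\xi\cap\ul\eta\ne0$.
\item If $\eta\in\I$ and $x\in\ul\eta^\perp\setminus\ul\eta$, then the linear form $[\,\cdot\,,\eta,x]$ is a non-zero multiple of $D(\,\cdot\,,\eta)$.
\item There is $c_0>0$ such that, for all $\zeta\in K\xi_0$ and $x\in V$, the linear form $[\zeta,\,\cdot\,,x]$ on $E$ has norm at least $c_0\operatorname{dist}(x,\ul\zeta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The planes $\ul\xi,\ul\eta$ are graphs of linear isometries $a,a':V_-\to V_+$. Up to a positive factor, $\xi\cdot\eta=\det(1+a^Ta')$ and $D(\xi,\eta)=\det(1-a^Ta')$. Since $\|a^Ta'\|\le1$, this gives 1. The two forms in 2 are non-zero and factor through the line $\Lambda^3(V/\ul\eta^\perp)$.

For 3 we may take $\zeta=\xi_0$. It suffices to show that $[\xi_0,E,x]=0$ implies $x\in\ul{\xi_0}$. The number $[\xi_0,\eta_0,x]$ is a fixed non-zero multiple of $\langle p_0,x\rangle$, so $x\perp p_0$. Let $X$ be a root vector of a positive short root. Then $\exp X$ fixes $\xi_0$, and $[\xi_0,\exp(X)\eta_0,x]=0$ gives $x\perp Xp_0$. The three vectors $Xp_0$ span $\ul{\xi_0}$. Hence $x$ is orthogonal to $\ul{\xi_0}\oplus\R p_0=\ul{\xi_0}^\perp$.
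\end{proof}

\subsection{The decomposition $y=w+Pw$}\label{sub:split}

\begin{proof}[Proof of Proposition \ref{prop:split}]
The bundle $\Gamma\backslash(V\times L/K)\to\Gamma\backslash V$ has contractible fibre, so it has a section. This is an equivariant map $V\to L/K\cong\mathcal P$, which we take as $P$. The first assertion follows because $C$ is compact. Lemma \ref{lem:discrete} gives $\|P(y)\|\to\infty$.

Write $y=\gamma x$ with $x\in C$. Then
$$w=y-Pw=\gamma\big(x-\ell(\gamma)^{-1}Pw\big).$$
If $w$ is bounded, then $\gamma$ sends a bounded point to a bounded point. By properness $\gamma$ lies in a finite set, so $y$ is bounded. Finally, $w\cdot y=y\cdot(1+P)^{-1}y>0$.
\end{proof}

\subsection{A lemma on line fields}

\begin{lemma}\label{lem:top}
Let $B\subset V$ be an open ball about $0$, and let $\nu:V\setminus B\to V\setminus\{0\}$ be homotopic to the inclusion. Let $T(y)$ be a symmetric operator on $V_-$ depending continuously on $y\in V\setminus B$. Let $Z$ be the set of $y$ such that
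\begin{itemize}
\item $\nu(y)\in V_-$, and
\item the quadratic form $x\cdot T(y)x$ is a multiple of $|x|^2$ on the plane $V_-\cap\nu(y)^\perp$.
\end{itemize}
Then $Z$ meets the boundary of every compact smooth domain $\Omega$ whose interior contains $\overline B$.
\end{lemma}

\begin{proof}
Suppose that $Z\cap\partial\Omega=\emptyset$. The map $\nu/|\nu|:\partial\Omega\to S^6$ has degree one. Approximate it by a smooth map $\nu'$ transverse to $S^2=S^6\cap V_-$. Then $\Sigma=\nu'^{-1}(S^2)$ is a closed oriented surface. The map $\nu':\Sigma\to S^2$ has degree one, as one sees by counting the preimages of a regular value. So $\nu'^*TS^2$ has Euler number $2$.

If the approximation is close, then by compactness the form of $T(y)$ has two distinct eigenvalues on $V_-\cap\nu'(y)^\perp$ for every $y\in\Sigma$. The eigenlines of the larger eigenvalue form a line subbundle of $\nu'^*TS^2$. This forces the Euler number to vanish, a contradiction.
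\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Assume that such a group $\Gamma$ exists. We may take it torsion-free with $\ell(\Gamma)\subset L$. A Zariski dense subgroup of $L$ contains a loxodromic element \cite{ben}. So there are $g\in\Gamma$, trivectors $\xi,\eta\in L\xi_0$ and a decomposition
$$V=\ul\xi\oplus\R n\oplus\ul\eta,\qquad n\perp\ul\xi+\ul\eta,\qquad\langle n,n\rangle=1,$$
such that $\ell(g)$ fixes $n$, and all its eigenvalues have modulus $>1$ on $\ul\xi$ and $<1$ on $\ul\eta$. In particular $\ell(g)\xi=\rho\xi$ and $\ell(g)\eta=\rho^{-1}\eta$ with $\rho>1$.

Place the origin on the invariant line of $g$, so that $gx=\ell(g)x+\alpha n$. The action is free, so $\alpha\ne0$. Choose the sign of $n$ so that $\alpha>0$, and orient $V$ so that $[\xi,\eta,n]>0$.

\begin{proposition}\label{prop:sign}
For every $\varepsilon>0$ there is $r_0$ with the following property. If $\gamma\in\Gamma$, $A=\ell(\gamma)$, $r\ge r_0$ and $b(\gamma)=x'+Ax''$ with $|x'|,|x''|\le r$, then
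$$[A\xi,\eta,b(\gamma)]\ge-\varepsilon\,r\,N(A).$$
\end{proposition}

\begin{proof}
Suppose that the inequality fails along a sequence with $r\to\infty$. Write $b=b(\gamma)$ and $N=N(A)$. The constants below are uniform along the sequence. We have
$$[A\xi,\eta,b]=[A\xi,\eta,x']+[\xi,A^{-1}\eta,x''].$$
Hence one of $|A\xi\wedge\eta|$ and $|\xi\wedge A^{-1}\eta|$ is at least a constant times $N$. The trivectors $A\xi/N$ and $A^{-1}\eta/N$ are bounded. By Lemma \ref{lem:tri}(1), the wedge product vanishes wherever $D$ does. By compactness,
\begin{equation}\label{eq:D}
D(A\xi,\eta)=D(\xi,A^{-1}\eta)\ge cN
\end{equation}
for some $c>0$. So the pairs $(A\ul\xi,\ul\eta)$ and $(\ul\xi,A^{-1}\ul\eta)$ are uniformly transverse, and $|A\xi|$ and $|A^{-1}\eta|$ are comparable to $N$. Since $\|\Lambda^2A^{\pm1}\|\le N$, the least singular values of $A|_{\ul\xi}$ and $A^{-1}|_{\ul\eta}$ are bounded below.

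Let $n'$ be the vector orthogonal to $A\ul\xi+\ul\eta$ with $n'\equiv n \bmod\ul\eta$. Then $\langle n',n'\rangle=1$, both $n'$ and $A^{-1}n'$ are bounded, and $A^{-1}n'\equiv\pm n\bmod\ul\xi$. Put $\kappa=[\xi,\eta,n]/D(\xi,\eta)>0$. Lemma \ref{lem:tri}(2), applied on each side, gives
$$\kappa D(A\xi,\eta)=[A\xi,\eta,n']=[\xi,A^{-1}\eta,A^{-1}n']=\pm\kappa D(\xi,A^{-1}\eta).$$
Thus $A^{-1}n'\equiv n\bmod\ul\xi$.

Write $b=Ax_1+sn'+x_2$ with $x_1\in\ul\xi$ and $x_2\in\ul\eta$. Decompose $x'$ using the first transverse pair and $x''$ using the second. Together with the bounds on singular values, this shows that $x_1$, $s$ and $x_2$ are $O(r)$. Also $s\kappa D(A\xi,\eta)=[A\xi,\eta,b]<-\varepsilon rN$, so $s\le-c'r$ for some $c'>0$.

Consider $x=-x_1-\frac s2A^{-1}n'$. Then $\gamma x=x_2+\frac s2n'$. Both points have norm $O(r)$, and
$$x\in\ul\xi-\tfrac s2n,\qquad\gamma x\in\ul\eta+\tfrac s2n.$$
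Let $k=\lfloor-s/(2\alpha)\rfloor$, which is comparable to $r$. The $n$-components of $g^{-k}x$ and $g^k\gamma x$ have absolute value at most $\alpha$, and their other components tend to zero exponentially. So $g^k\gamma g^k$ sends a bounded point to a bounded point, and it stays in a finite set. But \eqref{eq:D} gives
$$D\big(\ell(g^k\gamma g^k)\xi,\eta\big)=\rho^{2k}D(A\xi,\eta)\to\infty,$$
a contradiction.
\end{proof}

\subsection{The orthogonal vector field}

We now average the vectors $n'$ to obtain a continuous field. By Zariski density there is a finite set $\Phi\subset\Gamma$ such that each of the families $\{\ell(\delta)\xi\}_{\delta\in\Phi}$ and $\{\ell(\delta)\eta\}_{\delta\in\Phi}$ spans $E$. For $y\ne0$ write $P=P(y)$, $N=N(P)$, $w=w(y)$ and $u=w/|w|$. Define
$$\omega(y)=\sum_{\gamma\in\Gamma}\psi(\gamma^{-1}y)\sum_{\delta\in\Phi}P^{-1}\ell(\gamma\delta)\xi,\qquad\omega_-=\sum_{\delta\in\Phi}\ell(\delta)\eta.$$
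The sum defining $\omega(y)$ has a bounded number of non-zero terms, each a bounded element of $\I$. For $y\in\gamma C$, the trivectors $P^{-1}\ell(\gamma\delta)\xi$, $\delta\in\Phi$, are the images of a fixed spanning family of $E$ under a bounded element of $L$. We express this by saying that they \emph{span $E$ uniformly}.

Define $\beta(y)\in V$ by
\begin{equation}\label{eq:beta}
\beta\cdot x=N^{-1}[P\omega,\omega_-,x+Px]=N^{-1}\big([P\omega,\omega_-,x]+[\omega,P^{-1}\omega_-,x]\big).
\end{equation}
The field $\beta$ is continuous. The last expression shows that $|\beta|\le M$ for a constant $M$.

\begin{lemma}\label{lem:pos}
There is $c>0$ such that $\beta\cdot u\ge c$ outside a compact set.
\end{lemma}

\begin{proof}
Consider the bilinear form $F(\zeta,\zeta')=N^{-1}[P\zeta,\zeta',u+Pu]$ on $E$. We have
$$F(\xi_P,\zeta')=[\xi_P,\zeta',u+Pu],\qquad F(\zeta,\eta_P)=[\zeta,\eta_P,u+P^{-1}u].$$
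The operator $P$ is symmetric and positive, and it preserves $\ul{\xi_P}$ and $\ul{\eta_P}$. These two planes are orthogonal in the Euclidean sense. By Lemma \ref{lem:tri}(3),
$$\|F\|\ge c_0\max\big(\operatorname{dist}(u,\ul{\xi_P}),\operatorname{dist}(u,\ul{\eta_P})\big)\ge c_0/\sqrt2.$$

Let $y\in\gamma C$ and $\delta,\delta'\in\Phi$. Put $\gamma'=\delta'^{-1}\gamma\delta$ and $A=\ell(\gamma')$. Then $N(A)$ is comparable to $N$, and
\begin{equation}\label{eq:term}
F\big(P^{-1}\ell(\gamma\delta)\xi,\ \ell(\delta')\eta\big)=\frac{[A\xi,\eta,\ell(\delta')^{-1}y]}{N|w|}.
\end{equation}
The difference $b(\gamma')-\ell(\delta')^{-1}y$ has the form $z+Az'$ with $z,z'$ bounded, so it changes the numerator by $O(N)$. Moreover,
$$\ell(\delta')^{-1}y=\ell(\delta')^{-1}w+A\big(\ell(\gamma\delta)^{-1}Pw\big).$$
So Proposition \ref{prop:sign} applies with $r$ a constant times $|w|$. Since $|w|\to\infty$, each number \eqref{eq:term} is at least $-o(1)$ as $y\to\infty$.

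By uniform spanning and the lower bound on $\|F\|$, for each $\gamma$ one of these numbers has absolute value bounded below. For large $y$ that number is positive. Hence their sum over $\delta,\delta'$ is bounded below by a positive constant. Finally, $\beta\cdot u=F(\omega,\omega_-)$ is a convex combination of these sums.
\end{proof}

The next two lemmas restrict the points at which $\beta$ can be close to $V_-$.

\begin{lemma}\label{lem:reg}
There is $C_3>0$ such that $\beta\cdot p_0\ne0$ whenever $\lambda_3\ge C_3$.
\end{lemma}

\begin{proof}
We have $N^{-1}P\omega=(\omega\cdot\xi_P)\xi_P+O(e^{-\lambda_3})$. Therefore
$$\beta\cdot p_0=2(\omega\cdot\xi_P)[\xi_P,\omega_-,p_0]+O(e^{-\lambda_3}).$$
By Lemma \ref{lem:tri}(2), $|[\xi_P,\omega_-,p_0]|$ is a fixed positive multiple of $D(\xi_P,\omega_-)=\eta_P\cdot\omega_-$. All terms of the sums $\omega\cdot\xi_P$ and $\eta_P\cdot\omega_-$ are non-negative by Lemma \ref{lem:tri}(1). Since $\xi_P,\eta_P\in E$, uniform spanning shows that both sums are bounded below by a positive constant.
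\end{proof}

\begin{lemma}\label{lem:sing}
There are $C_2\ge C_3$ and $\varepsilon_0>0$ such that no point $y$ satisfies all of the following conditions:
\begin{enumerate}
\item $\lambda_3\le C_3$ and $\lambda_2\ge C_2$;
\item the projection of $u$ onto $\operatorname{span}(p_1,m_1,p_2,m_2)$ has norm at most $\varepsilon_0$;
\item $\beta\cdot p_0=\beta\cdot p_3=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise there is a sequence of such points with $\lambda_2\to\infty$ and $\varepsilon_0\to0$. In particular $y\to\infty$. Pass to a subsequence along which $\lambda_3$, $u$, $\beta$ and the vectors $p_i,m_i$ converge, and denote the limits by the same letters. Let $V^0=\operatorname{span}(p_0,p_3,m_3)$, and let $P^0$ be the limit of $P$ on this subspace. Then $u\in V^0$ and $\beta\cdot u\ge c$. Together with condition 3 this gives $\beta\cdot m_3\neq0$.

Put $\pi=(p_1+m_1)\wedge(p_2+m_2)$. Since $\lambda_2\to\infty$, the limit of $N^{-1}\Lambda^3P$ has image in $\pi\wedge V^0$. After passing to a further subsequence, each term of $N^{-1}P\omega$ converges to an element $\pi\wedge z_j$ of $\I\cup\{0\}$ with $z_j\in V^0$. The vectors $z_j$ are isotropic. By the orientation condition in the definition of $\I$, they lie in the same half of the light cone of $V^0\cong\R^{2,1}$. So $N^{-1}P\omega\to\pi\wedge z$, where $z\in V^0$ and $\langle z,z\rangle\le0$.

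For $x\in V^0$, formula \eqref{eq:beta} and condition 3 give in the limit
$$(\beta\cdot m_3)\;m_3\cdot(1+P^0)^{-1}x=[\pi\wedge z,\omega_-,x].$$
The left side is not identically zero, so $z\ne0$. The right side vanishes at $x=z$, so $m_3\cdot(1+P^0)^{-1}z=0$.

Write $z=z_0p_0+z_+(p_3+m_3)+z_-(p_3-m_3)$. Then $z_0^2+4z_+z_-\le0$, so $z_+z_-\le0$ and $(z_+,z_-)\ne(0,0)$. It follows that
$$m_3\cdot(1+P^0)^{-1}z=\frac{z_+}{1+e^{\lambda_3}}-\frac{z_-}{1+e^{-\lambda_3}}\ne0,$$
a contradiction.
\end{proof}

\subsection{The exceptional set}

Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,C_2]$ and to $1$ on $[C_2+1,\infty)$. Put $T=\chi(|\log P|)$. This symmetric operator depends continuously on $y$, annihilates $p_0$, and acts on $\operatorname{span}(p_i,m_i)$ as the scalar $\chi(\lambda_i)$. In particular it preserves $V_-$.

Choose an open ball $B$ about $0$ outside which $\beta\cdot u\ge c$ and $\lambda_1\ge C_2+1$. Fix $R\ge\max\big(M^2/(2c),\,6M/\varepsilon_0\big)$, and define on $V\setminus B$
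$$\nu=R\,Tu+(1-T)\beta.$$
Since $0\le T\le1$,
$$\nu\cdot u\ge R|Tu|^2-M|Tu|+c\ge c/2.$$
So $|\nu|\ge c/2$ and $\nu$ is homotopic to $w$ in $V\setminus\{0\}$. By Proposition \ref{prop:split} it is homotopic to the inclusion. Let $Z$ be the set attached to $\nu$ and $T|_{V_-}$ in Lemma \ref{lem:top}. Denote by $v=(p_1+m_1)/\sqrt2$ the top eigenvector of $P$.

\begin{proposition}\label{prop:Z}
Put $c_1=c/(4R)$. At every point of $Z$,
$$\lambda_2\le C_2+1\qquad\text{and}\qquad|w\cdot v|\ge c_1|w|.$$
\end{proposition}

\begin{proof}
On $Z$ we have $\nu\in V_-$, so $\beta\cdot p_0=\nu\cdot p_0=0$. By Lemma \ref{lem:reg}, $\lambda_3<C_3$. Hence $T$ annihilates $p_3$ and $m_3$, and $\beta\cdot p_3=\nu\cdot p_3=0$.

In the basis $m_1,m_2,m_3$ the operator $T|_{V_-}$ is $\operatorname{diag}(1,t,0)$ with $t=\chi(\lambda_2)$. If its form is a scalar multiple of $|x|^2$ on a plane, the scalar equals $t$ by interlacing of eigenvalues. So $(1-t)x_1^2-tx_3^2$ vanishes on $V_-\cap\nu^\perp$. This means that
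$$\nu/|\nu|=\pm\sqrt{1-t}\;m_1\pm\sqrt t\;m_3.$$

Suppose that $t\ge1/2$. Then $\lambda_2>C_2$ and $|\nu|\le\sqrt2\,|\nu\cdot m_3|=\sqrt2\,|\beta\cdot m_3|\le\sqrt2M$. Hence $R|Tu|\le3M$. The projection of $u$ onto $\operatorname{span}(p_1,m_1,p_2,m_2)$ then has norm at most $2|Tu|\le\varepsilon_0$. This contradicts Lemma \ref{lem:sing}.

So $t<1/2$, and $\lambda_2\le C_2+1$. Since $\chi(\lambda_1)=1$, we get
$$R\,u\cdot p_1=\nu\cdot p_1=0,\qquad R\,|u\cdot m_1|=|\nu\cdot m_1|\ge\frac{c}{2\sqrt2}.$$
This is the second inequality.
\end{proof}

For $L=G_{2(2)}$ the proof is already finished. There $\lambda_1=\lambda_2+\lambda_3$, so $Z$ is bounded, contrary to Lemma \ref{lem:top}. For $SO(4,3)$ we use the discreteness of $\ell(\Gamma)$ once more.

\subsection{Completion of proof of Theorem \ref{thm:main}}

Put $\lambda(\gamma)=\log\|\ell(\gamma)\|$. For $y\in\gamma C$ this differs from $\lambda_1(y)$ by a bounded amount. Define
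$$\mathcal Z=\{\gamma\in\Gamma:\gamma C\cap(Z\cup\overline B)\ne\emptyset\},\qquad\Phi_0=\{\delta\in\Gamma:\delta C\cap C\ne\emptyset\},$$
and $J=1+\max_{\delta\in\Phi_0}\lambda(\delta)$.

\begin{lemma}\label{lem:freeze}
There is a finite symmetric set $\Phi_1\supset\Phi_0$ with the following property. Let $\Psi\subset\Gamma$ be finite. Then for all but finitely many $\gamma\in\mathcal Z$,
$$\gamma'\in\mathcal Z\cap\gamma\Psi\ \text{ and }\ |\lambda(\gamma')-\lambda(\gamma)|\le J\quad\Longrightarrow\quad\gamma^{-1}\gamma'\in\Phi_1.$$
\end{lemma}

\begin{proof}
After discarding finitely many $\gamma$, we can choose $y\in Z\cap\gamma C$ and $y'\in Z\cap\gamma'C$. Primes denote quantities evaluated at $y'$. We have $y'=y+Pz$ with $|z|$ bounded in terms of $\Psi$. Since $|w|\to\infty$, we may discard finitely many more $\gamma$ and assume that $|z|\le c_1|w|/2$. From now on, no constant depends on $\Psi$.

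We have $y'=w+P(w+z)$. By Proposition \ref{prop:Z}, $|y'\cdot v|\ge e^{\lambda_1}c_1|w|/2$, and the component of $y'$ Euclidean-orthogonal to $v$ is $O(|w|)$. So the lines $\R y'$ and $\R v$ make an angle $O(e^{-\lambda_1})$. The same computation at $y'$, with $z=0$, shows that $\R y'$ and $\R v'$ make an angle $O(e^{-\lambda_1'})$. Moreover $\lambda_1-\lambda_1'$ is bounded. Since $SO(4)\times SO(3)$ is transitive on isotropic lines, we can write $v'=\pm kv$ with
$$k=\exp X,\qquad X\in\mathfrak{so}(4)\oplus\mathfrak{so}(3),\qquad|X|=O(e^{-\lambda_1}).$$

Let $a\in SO_0(4,3)$ multiply $v$ by $e^{\lambda_1}$, multiply $\sigma v$ by $e^{-\lambda_1}$, and fix the orthogonal complement of these vectors. Since $\lambda_2$, $\lambda_2'$ and $\lambda_1-\lambda_1'$ are bounded, the elements $P^{-1}a$ and $(ka)^{-1}P'$ are bounded. The eigenvalues of $\operatorname{Ad}a$ on $\mathfrak{so}(4,3)$ are $1$ and $e^{\pm\lambda_1}$, so $a^{-1}ka$ is bounded too. Hence $P^{-1}P'$ is bounded, and so is $\ell(\gamma^{-1}\gamma')$. By Lemma \ref{lem:discrete}, $\gamma^{-1}\gamma'$ lies in a finite set independent of $\Psi$.
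\end{proof}

Make $\mathcal Z$ into a locally finite graph by joining $\gamma\neq\gamma'$ when $\gamma^{-1}\gamma'\in\Phi_1$ and $|\lambda(\gamma)-\lambda(\gamma')|\le J$. Distinct vertices with $\gamma C\cap\gamma'C\ne\emptyset$ are joined.

This graph has an infinite component. Suppose not. Let $\mathcal Z'$ be the union of the components containing some $\gamma$ with $\gamma C\cap\overline B\ne\emptyset$. Then $\mathcal Z'$ is finite. The compact set $\mathcal Z'C$ contains $\overline B$ and is disjoint from the closed set $(\mathcal Z\setminus\mathcal Z')C$, and together they cover $Z$. The boundary of a small smooth neighbourhood of $\mathcal Z'C$ then misses $Z$, contrary to Lemma \ref{lem:top}.

So the graph contains a geodesic ray $\gamma_0,\gamma_1,\dots$ The vertices $\gamma_i$ and $\gamma_{i+2}$ are distinct and not joined. Lemma \ref{lem:freeze} with $\Psi=\Phi_1^2$ gives
$$|\lambda(\gamma_{i+2})-\lambda(\gamma_i)|>J\quad\text{for all large }i.$$
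Each increment $\lambda(\gamma_{i+1})-\lambda(\gamma_i)$ has absolute value at most $J$. So for large $i$, consecutive increments have the same sign. Since $\lambda(\gamma_i)\to\infty$, they are positive, and $\lambda(\gamma_{i+2})>\lambda(\gamma_i)+J$. Now
$$b(\gamma_{i+1})-b(\gamma_i)=\ell(\gamma_i)\,b(\gamma_i^{-1}\gamma_{i+1})=O(e^{\lambda(\gamma_i)}).$$
Summing a geometric series gives $|b(\gamma_i)|=O(e^{\lambda(\gamma_i)})$.

For large $i$ choose $y_i\in Z\cap\gamma_iC$. Then $|y_i|=O(e^{\lambda_1(y_i)})$. On the other hand, Proposition \ref{prop:Z} gives $|y_i|\ge c_1e^{\lambda_1(y_i)}|w(y_i)|$. So $w(y_i)$ is bounded although $y_i\to\infty$. This contradicts Proposition \ref{prop:split}.\hfill$\square$

\section{Proof of Theorem \ref{thm:irr}}\label{sec:irr}

We may assume that $\Gamma$ is torsion-free and that the Zariski closure $L$ of $\ell(\Gamma)$ is connected. Suppose that $L$ is irreducible. Then it is reductive. The dimension is odd, so $V$ is absolutely irreducible and the centre of $L$ consists of scalars. Every element of $L$ has eigenvalue $1$, so the centre is trivial.

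Since $7$ is prime, the complexification of $L$ is simple. It is of type $A_1$, $G_2$, $B_3$ or $A_6$. Type $A_6$ is excluded by the eigenvalue condition, so $L$ appears in Table \ref{tab}. By Lemma \ref{lem:discrete}, $\Gamma$ embeds discretely in $L$, and therefore $\dim L/K\ge7$. This excludes the first row. The second row is excluded by Theorem \ref{thm:known}(3), and the last two by Theorem \ref{thm:main}.\hfill$\square$

\section{Proof of Theorem \ref{thm:flat}}

By Theorem \ref{thm:known} we may assume that $(p,q)=(4,3)$. Suppose that $\Gamma$ is not virtually solvable. Take it torsion-free with connected Zariski closure, and let $L$ be the Zariski closure of $\ell(\Gamma)$. By Theorem \ref{thm:known}(2), a semisimple Levi subgroup of $L$ has a simple factor $S$ of real rank at least two.

The simple subalgebras of $\mathfrak{so}(7,\mathbb C)$ of rank at least two have types $B_3$, $G_2$, $A_3$, $B_2$ and $A_2$. By Theorem \ref{thm:irr}, $S$ is reducible on $V$. This leaves the following Lie algebras and decompositions of $V$:
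$$\mathfrak{so}(3,3),\ \mathfrak{so}(4,2):\ 6+1;\qquad\mathfrak{so}(3,2):\ 5+1+1;\qquad\mathfrak{sl}(3,\R):\ 3+3^*+1.$$
In each case the centralizer is abelian, so $S$ is the whole semisimple Levi subgroup. Let $V_1$ be the sum of the non-trivial summands. It is non-degenerate.

\emph{Case 1: $L$ preserves $V_1$.} The isometry group of $V/V_1$ is solvable. So some term $\Gamma'$ of the derived series of $\Gamma$ acts trivially on $V/V_1$. It acts freely and properly on $V_1$, and the Zariski closure of $\ell(\Gamma')$ contains $S$. If $\dim V_1=5$, this contradicts Theorem \ref{thm:ams}. If $\dim V_1=6$, a generic element of $S$ has no eigenvalue $1$ on $V_1$. Then some non-trivial element of $\Gamma'$ has a fixed point, which is impossible.

\emph{Case 2: $L$ does not preserve $V_1$.} Then $L$ is not reductive, so it preserves a non-zero isotropic subspace $I$. Either $\mathfrak s=\mathfrak{so}(3,2)$ and $\dim I=1$, or $\mathfrak s=\mathfrak{sl}(3,\R)$ and $\dim I=3$.

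Let $\mathfrak n$ be the nilradical of the parabolic subalgebra stabilizing $I$. As an $S$-module, $\mathfrak n\cong V_1$ in the first case. In the second case $\mathfrak n\cong I\oplus\Lambda^2I$, where $\Lambda^2I=[\mathfrak n,\mathfrak n]$ preserves $V_1$. The Lie algebra of the unipotent radical of $L$ is an $S$-invariant subalgebra of $\mathfrak n$ which does not preserve $V_1$. So it equals $\mathfrak n$. It follows that $L$ has trivial centre and that its only invariant subspaces are $0$, $I$, $I^\perp$ and $V$. If $\dim I=1$, then $L$ acts faithfully on $V/I$.

\begin{lemma}\label{lem:transl}
In Case 2, the group $\Gamma$ contains a non-trivial translation. If $\dim I=1$ and the translations in $\Gamma$ span $I$, then the group induced by $\Gamma$ on $V/I$ also contains a non-trivial translation.
\end{lemma}

\begin{proof}
Let $(\Gamma',V')$ be either of the two crystallographic actions, with $\Gamma'$ replaced by a torsion-free subgroup of finite index. Let $\Delta$ be the kernel of the projection of $\Gamma'$ to the adjoint group of $S$. It is solvable. The image of the projection is discrete, by Theorem \ref{thm:aus} and Zariski density.

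Suppose that $\Delta$ is trivial. Then $\dim V'$ is at most the dimension of the symmetric space of $S$, which is $5$ for $\mathfrak{sl}(3,\R)$ and $6$ for $\mathfrak{so}(3,2)$. So $V'=V/I$, $\mathfrak s=\mathfrak{so}(3,2)$, and $\Gamma'$ is isomorphic to a cocompact lattice. A lattice in a simple group of real rank at least two has vanishing first cohomology in every finite-dimensional real representation (\cite{mar91}, Chapter IX). So $\Gamma'$ has a fixed point, which is impossible.

Let $\Delta_0$ be the last non-trivial term of the derived series of $\Delta$, and let $\mathcal A$ be its Zariski closure. Then $\ell(\mathcal A)$ is an abelian normal subgroup of $L$. Its semisimple elements are central, hence trivial. So $\mathcal A$ is unipotent, $\Delta_0$ is a cocompact lattice in it, and $\mathcal A$ acts properly and therefore freely on $V'$.

Suppose that $\ell(\mathcal A)\ne1$. Its Lie algebra is then the centre $\mathfrak z$ of $\mathfrak n$. Place the origin at a fixed point of a semisimple Levi subgroup of the Zariski closure of $\Gamma'$, and identify this subgroup with $S$. By complete reducibility, the Lie algebra of $\mathcal A$ contains affine vector fields
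$$x\mapsto Xx+\tau(X),\qquad X\in\mathfrak z,$$
where $\tau:\mathfrak z\to V'$ is linear and $S$-equivariant.

If $\dim I=1$, then $\tau(X)=sXv^*$ for some $s\in\R$, where $v^*\notin I^\perp$ is an $S$-fixed vector. All these fields vanish at $-sv^*$. If $\dim I=3$, then $\tau$ is $s$ times the isomorphism $\Lambda^2I\cong I^*$, and $X\tau(X')$ is $s$ times the cross product of $X$ and $X'$. Commutativity means that $X\tau(X')=X'\tau(X)$. So $s=0$, and the fields vanish at the origin. In both cases $\mathcal A$ does not act freely. Hence $\ell(\mathcal A)=1$, and $\Delta_0$ consists of translations.
\end{proof}

Pass to the quotient by the span of the translations. If this quotient is $V/I$ with $\dim I=1$, do so a second time. By Lemma \ref{lem:transl} and the list of invariant subspaces, we arrive at a crystallographic group in dimension at most $4$. It is a quotient of $\Gamma$ by a virtually solvable subgroup, and it is virtually solvable by Theorem \ref{thm:known}(1). So the connected Zariski closure of $\Gamma$ is solvable, a contradiction.\hfill$\square$

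\section{Comparison with known results}

For flat pseudo-Riemannian manifolds, Auslander's conjecture was known in Lorentzian signature \cite{gk}, in signature $(n-2,2)$ \cite{ams05}, and in dimension at most six \cite{ams20}. Signature $(4,3)$ is the first case outside this list. Theorem \ref{thm:flat} takes the following geometric form.

\begin{corollary}
Every closed, geodesically complete, flat pseudo-Riemannian manifold of dimension seven has virtually solvable fundamental group.
\end{corollary}

Choi \cite{choi} studies complete affine manifolds under the assumption that the linear holonomy is Anosov. We make no such assumption. Lemmas \ref{lem:sing} and \ref{lem:freeze} deal with the elements whose Cartan projections stay near a wall, which is the situation that the Anosov hypothesis is designed to avoid.

For Zariski dense orthogonal holonomy there is the following companion to Theorem \ref{thm:ams}.

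\begin{theorem}[\cite{ams11}]
If $p,q\geq1$ and $|p-q|\ge2$, then no properly discontinuous affine group of $\R^{p+q}$ has linear part Zariski dense in $SO(p,q)$.
\end{theorem}

\begin{corollary}
If $3\le p+q\le10$, then no crystallographic group of $\R^{p+q}$ has linear part Zariski dense in $SO(p,q)$.
\end{corollary}

\begin{proof}
The definite case is Bieberbach's theorem. For $p=q$, a generic element has no eigenvalue $1$. By the preceding theorem and Theorem \ref{thm:ams}, only the signatures $(2,1)$ and $(4,3)$ remain. The first is covered by \cite{fg} and the second by Theorem \ref{thm:main}.
\end{proof}

We do not prove Auslander's conjecture for all affine manifolds of dimension seven. The remaining case is that of virtually reducible linear holonomy preserving no non-degenerate quadratic form. We also do not treat $SO(q+1,q)$ for odd $q\ge5$, since Lemma \ref{lem:top} and Proposition \ref{prop:Z} use that $\dim V_-=3$.

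\begin{thebibliography}{99}

\bibitem{ams02} H. Abels, G. A. Margulis, G. A. Soifer, On the Zariski closure of the linear part of a properly discontinuous group of affine transformations, J. Differential Geom. 60 (2002), 315--344.

\bibitem{ams05} H. Abels, G. A. Margulis, G. A. Soifer, The Auslander conjecture for groups leaving a form of signature $(n-2,2)$ invariant, Israel J. Math. 148 (2005), 11--21.

\bibitem{ams11} H. Abels, G. A. Margulis, G. A. Soifer, The linear part of an affine group acting properly discontinuously and leaving a quadratic form invariant, Geom. Dedicata 153 (2011), 1--46.

\bibitem{ams20} H. Abels, G. A. Margulis, G. A. Soifer, The Auslander conjecture for dimension less than 7, arXiv:2011.12788.

\bibitem{aus} L. Auslander, The structure of complete locally affine manifolds, Topology 3, Suppl. 1 (1964), 131--139.

\bibitem{ben} Y. Benoist, Propri\'et\'es asymptotiques des groupes lin\'eaires, Geom. Funct. Anal. 7 (1997), 1--47.

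\bibitem{bt} M. Boche\'nski, A. Tralle, Standard compact Clifford-Klein forms and Lie algebra decompositions, arXiv preprint, December 2022.

\bibitem{choi} S. Choi, Complete affine manifolds with Anosov holonomy groups, preprint.

\bibitem{fg} D. Fried, W. M. Goldman, Three-dimensional affine crystallographic groups, Adv. Math. 47 (1983), 1--49.

\bibitem{gk} W. M. Goldman, Y. Kamishima, The fundamental group of a compact flat Lorentz space form is virtually polycyclic, J. Differential Geom. 19 (1984), 233--240.

\bibitem{kmt} F. Kassel, Y. Morita, N. Tholozan, Compact quotients of homogeneous spaces and homotopy theory of sphere bundles, arXiv:2601.05857.

\bibitem{kt} F. Kassel, N. Tholozan, Sharpness of proper and cocompact actions on reductive homogeneous spaces, arXiv:2410.08179.

\bibitem{mar83} G. A. Margulis, Free completely discontinuous groups of affine transformations, Soviet Math. Dokl. 28 (1983), 435--439.

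\bibitem{mar91} G. A. Margulis, Discrete Subgroups of Semisimple Lie Groups, Springer, 1991.

\bibitem{rag} M. S. Raghunathan, Discrete Subgroups of Lie Groups, Springer, 1972.

\bibitem{so} G. A. Soifer, Affine crystallographic groups, Amer. Math. Soc. Transl. Ser. 2, 163 (1995), 165--170.

\bibitem{to90} G. Tomanov, The virtual solvability of the fundamental group of a generalized Lorentz space form, J. Differential Geom. 32 (1990), 539--547.

\bibitem{to16} G. Tomanov, Properly discontinuous group actions on affine homogeneous spaces, Proc. Steklov Inst. Math. 292 (2016), 260--271.

\end{thebibliography}

\end{document}
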